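\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newenvironment{pf}{\par\noindent{\bf Proof: }}{\hfill{\bf Q.E.D.}\par\medskip}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cF}{{\cal F}}
\newcommand{\fY}{{\mathfrak Y}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fz}{{\mathfrak z}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\ach}{\widehat{\rm ch}}
\newcommand{\aCH}{\widehat{\rm CH}}
\newcommand{\adeg}{\widehat{\rm deg}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\ov}{\overline}

\begin{document}
\title{An exact Hirzebruch proportionality principle\\ in Arakelov geometry}
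\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that replacing the Hodge bundle of an abelian scheme by its Hodge--Tate lattice at a prime $p$ removes the Euler factor at $p$ from K\"ohler's formula for the arithmetic Pontrjagin classes. In the limit over all primes, the Arakelov version of Hirzebruch's proportionality principle then holds without a correction factor. We extend this to compact Shimura varieties of abelian type: the arithmetic Chern numbers of their automorphic bundles with trivial central character become proportional to those of the compact dual, with Hirzebruch's constant and with no exceptional primes.
\end{abstract}

\section{Introduction}

The aim of this note is to remove the zeta values from K\"ohler's arithmetic proportionality principle \cite{K}, and to extend the resulting exact principle to other Shimura varieties. Let $\ov E$ be the Hodge bundle of a principally polarized abelian scheme of relative dimension $d$. Let $\check E$ be the tautological quotient bundle on the Lagrangian Grassmannian $B_d$ over $\Z$. K\"ohler computed the arithmetic Pontrjagin classes of $\ov E$. They differ from those of $\check E$ by terms containing $\zeta'/\zeta(1-2k)$, so his comparison of the two bundles involves a correction factor.

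We replace $E$, at each prime of a finite set $\Sigma$, by the image of the Hodge--Tate map, and we multiply the metric by an explicit constant. With $H_m=1+\frac12+\dots+\frac1m$, the resulting bundle satisfies (Theorem \ref{pont})
$$
\ach_{2k}(\ov E_\Sigma)=\Big(\frac{H_{2k-1}}2-\sum_{p\notin\Sigma}\frac{\log p}{p^{2k}-1}\Big)\,a(\ch_{2k-1}(E))\,.
$$
For $\Sigma=\emptyset$ this is K\"ohler's formula, rewritten with the functional equation. As $\Sigma$ grows it tends to the relation satisfied by $\check E$. In the limit one obtains a ring homomorphism on the whole Arakelov Chow ring of $B_d$ which maps Chern classes to Chern classes (Theorem \ref{hom}).

The main result is Theorem \ref{main}. Up to finite coverings and products, it treats every compact Shimura variety $S$ of abelian type. Let $\check S$ be the compact dual and $\kappa$ the constant of the classical principle. For each arithmetic Chern number $P$ of automorphic bundles with trivial central character, it gives an equality of real numbers
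$$
\lim_{x\to\infty}\adeg_S\,P(\mbox{Hodge--Tate lattices at all }p\le x)=\kappa\cdot\adeg_{\check S}\,P\,.
$$
Here the level and the underlying totally real field are arbitrary, and the primes of bad reduction are included.

For the usual integral structures, Maillot and R\"ossler conjectured formulae in terms of Artin $L$-functions and proved abelian cases away from certain primes \cite{MR1,MR2}. Arithmetic volumes have been computed for particular families, for instance in \cite{Ku,Ho,BH,JP,Yu}. A function field analogue is studied in \cite{FYZ}.

The lattices we use are not new. They are the $\omega^{\rm mod}$ of Pilloni and Stroh \cite{PS}, which rest on work of Fargues \cite{Fa}, and related norms define heights of points in \cite{PST}. The idea that $L'/L$ is a regularized sum of valuations of $p$-adic periods is due to Colmez \cite{Co}, who treated $\widehat c_1$ of CM abelian varieties. Theorem \ref{local} is an analogue in higher degrees of his local formula.

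We do not obtain the principle for all Shimura varieties. Chern numbers of non-compact varieties and the types $E_6$, $E_7$ are not treated. Neither are non-trivial central characters, which lead to the heights in Colmez's conjecture.

\section{Hodge--Tate lattices}

An arithmetic variety is an integral regular scheme, flat and quasi-projective over $\Z$. We follow the conventions of \cite{So}, with rational coefficients. Thus $a(\ker\partial\bar\partial)$ is an ideal of square zero, and the divisor of a prime $p$ has class $a(2\log p)$. Multiplying the squared norm of a bundle by $t$ changes $\ach_l$ by $-\log t\cdot a(\ch_{l-1})$.

Let $Y$ be an arithmetic variety and let $\Omega$ be an algebraic closure of its function field. An {\bf alteration} is an arithmetic variety $Y'$, projective and generically finite over $Y$, with function field in $\Omega$. By \cite{dJ}, alterations are cofinal among all integral schemes projective and generically finite over $Y$. Put
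$$
\fY=\varprojlim Y',\qquad \aCH(\fY)=\varinjlim\aCH(Y')\,.
$$
The local rings of $\fY$ are valuation rings of $\Omega$. Hence finitely generated torsion-free sheaves on $\fY$ are vector bundles. Finitely presented sheaves, and exact sequences of vector bundles, descend to some $Y'$. If $\varpi^p=p$, the Frobenius map $\Fr$ induces an isomorphism $\cO_\fY/\varpi\to\cO_\fY/p$.

Let $\cQ$ be a finitely presented sheaf on $\fY$ killed by a non-zero integer. Write $\cQ=V_0/V_1$ with vector bundles $V_1\subset V_0$. Give both the same metric and set
$$
\ach(\cQ):=\ach(\ov V_0)-\ach(\ov V_1)\,.
$$

\begin{lemma}\label{frob}
The class $\ach(\cQ)$ is well defined and additive in exact sequences. If $p\cQ=0$, then $\ach_l(\Fr_*\cQ)=p^{-l}\,\ach_l(\cQ)$.
\end{lemma}
\begin{pf}
Two presentations are dominated by their fibre product. If $V_0'\to V_0$ is onto, then $V_1'\to V_1$ is onto with the same kernel. These two exact sequences agree over $\C$, so their Bott--Chern classes cancel. This proves independence of all choices. Additivity follows by taking the preimage in $V_0$ of a subsheaf of $\cQ$.

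Now present $\Fr_*\cQ$ as $V_0/V_1$. A complete flag in the generic fibre of $V_0$ filters $\Fr_*\cQ$ with quotients $\cL/\cL(-D)$, where $\cL$ is a line bundle and $0\le D\le{\rm div}\,\varpi$. The corresponding filtration of $\cQ$ has quotients $\cL^p/\cL^p(-pD)$. The claim follows from
$$
\ach(\cL/\cL(-D))=e^{\widehat c_1(\ov\cL)}(1-e^{-[D]})\,.
$$
\end{pf}

Let $\pi:X\to Y$ be a principally polarized abelian scheme of relative dimension $d$, and let $E=\pi_*\Omega^1_{X/Y}$. If $\theta$ is the class of the polarization, we use the metric
$$
\|\alpha\|^2=\frac i{2\pi}\int\alpha\wedge\bar\alpha\wedge\frac{\theta^{d-1}}{(d-1)!}\,.
$$
Let $T_p$ be the Tate module of $X_\Omega$. Through the polarization, $u\in T_p$ defines homomorphisms $X[p^n]\to\mu_{p^n}$ over $\fY$. Pulling back $dt/t$ gives the Hodge--Tate maps $T_p\otimes\cO_\fY\to E/p^nE$. The {\bf Hodge--Tate lattice} $E_p\subset E$ is the preimage of the image of this map for $n=1$. It is a vector bundle on $\fY$, and its formation commutes with base change. We give it the metric of $E$.

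\begin{theor}\label{local}
Let $p$ be any prime and let $\zeta_p$ be a primitive $p$-th root of unity.

{\rm(i)} One has $(\zeta_p-1)E\subset E_p$. For each $m$ the Hodge--Tate map makes $E_p/p^m$ a Lagrangian quotient of $T_p\otimes\cO_\fY/p^m$.

{\rm(ii)} For $k\ge1$ one has in $\aCH(\fY)$
$$
\ach_{2k}(\ov E_p)-\ach_{2k}(\ov E)=\Big(\frac{\log p}{p^{2k}-1}-\frac{\log p}{p-1}\Big)\,a(\ch_{2k-1}(E))\,.
$$
\end{theor}

Part (i) is essentially known \cite{Fa,PS}, and we recover it along the way.

\begin{pf}
Take an alteration on which $E_p$ is a vector bundle, and an affine open subset of its normalization in $\Omega$. The $p$-adic completion $R$ of its coordinate ring is perfectoid and has no $p$-torsion. Let $A=W(R^\flat)$, with Frobenius $\varphi$. Let $q\in A$ be the Teichm\"uller lift of $(\zeta_p,\zeta_{p^2},\dots)$ and put $\xi=1+q+\dots+q^{p-1}$. Then $A/\xi=R$, and $q$ maps to $\zeta_p$.

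We use the following facts of Dieudonn\'e theory \cite[\S4]{ALB}. There is a fully faithful contravariant functor $\Gamma\mapsto\cM(\Gamma)$, compatible with base change, from $p$-divisible groups over $R$ to finite projective $A$-modules with an injective map $\varphi_\cM:\varphi^*\cM\to\cM$ whose cokernel is killed by $\xi$. The Hodge filtration gives a functorial exact sequence
$$
0\to{\rm Lie}\,\Gamma^\vee\to\cM/\xi\to\omega_\Gamma\to0\,,
$$
which identifies $\omega_\Gamma$ with ${\rm coker}\,\varphi_\cM$. Finally $\cM(\Q_p/\Z_p)=A$, and $\cM(\mu_{p^\infty})=Ae$ with $\varphi(e)=\xi e$.

Over the completion of $\Z_p[\zeta_{p^\infty}]$, the map $e\mapsto q-1$ is a morphism which is not divisible by $p$. It therefore comes from a generator of ${\rm Hom}(\Q_p/\Z_p,\mu_{p^\infty})=\Z_p(1)$. We use this generator and the Weil pairing to identify $T_p$ with its dual.

Put $\cM=\cM(X[p^\infty])$. An element of $T_p$ gives both a map $X[p^\infty]\to\mu_{p^\infty}$ and a map $\Q_p/\Z_p\to X[p^\infty]$. Functoriality yields
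$$
T_p\otimes A\stackrel\alpha\longrightarrow\cM\stackrel\beta\longrightarrow T_p\otimes A,\qquad\beta\alpha=q-1\,.
$$
The ranks agree and $q-1$ is not a zero divisor, so $\alpha\beta=q-1$ as well.

Modulo $\xi$, the composite of $\alpha$ with $\cM\to E_R$ is the Hodge--Tate map, and the restriction of $\beta$ to $E_R^*$ is its transpose, up to units. This follows from functoriality of the exact sequence. Since $\alpha\beta=q-1$, the image of the Hodge--Tate map contains $(\zeta_p-1)E_R\supset pE_R$. Hence this image is $E_{p,R}$. We obtain a commutative diagram
$$
\begin{array}{ccccccccc}
0&\to&E_R^*&\to&\cM/\xi&\to&E_R&\to&0\\
&&\downarrow&&\downarrow{\scriptstyle\beta}&&\downarrow{\scriptstyle\zeta_p-1}\\
0&\to&E_{p,R}^*&\to&T_p\otimes R&\to&E_{p,R}&\to&0\,.
\end{array}
$$
The lower row is a complex, because it is one after inverting $p$. It consists of a surjection and its transpose, so it is exact by counting ranks. This proves (i).

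The module $N={\rm coker}\,\beta$ is killed by $q-1$, and $\xi\equiv p$ modulo $q-1$. Therefore
$$
\cQ:=N/\xi N=N/pN\,.
$$
We compute $\cQ$ in both ways. The diagram gives
\begin{equation}\label{seq1}
0\to E_p^*/E^*\to\cQ\to E_p/(\zeta_p-1)E\to0\,.
\end{equation}
On the other hand, $\beta\varphi_\cM=\varphi^*\beta$ gives an exact sequence $0\to E_R\to\varphi^*N\to N\to0$. As $q-1$ is not a zero divisor in $R^\flat$, the map $\beta$ is injective modulo $p$. So $N$ has no $p$-torsion, and the sequence stays exact modulo $p$. Restricting scalars along the automorphism $\varphi$, we find
\begin{equation}\label{seq2}
0\to\Fr_*(E/p)\to\cQ\to\Fr_*\cQ\to0\,.
\end{equation}
All these modules are finitely presented over $R/p$, and both sequences commute with base change in $R$. They therefore define exact sequences of sheaves on $\fY$.

Put $b=2\log p\cdot a(\ch_{2k-1}(E))=\ach_{2k}(E/p)$. By Lemma \ref{frob}, the sequences (\ref{seq2}) and (\ref{seq1}) give
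$$
\frac b{p^{2k}-1}=\ach_{2k}(\cQ)=2\big(\ach_{2k}(\ov E_p)-\ach_{2k}(\ov E)\big)+\frac b{p-1}\,.
$$
\end{pf}

\section{Pontrjagin classes and the Lagrangian Grassmannian}

The global input is due to K\"ohler \cite{K} and, for automorphisms of higher order, to Maillot and R\"ossler \cite{MR2}. The fixed point formula assumed in \cite{K} has since been proved; see \cite{Tang,MR2}. We recall the computation because we need the contribution of every prime. Euler's constant is denoted by $\gamma$.

\begin{prop}\label{koehler}
If $2$ or $3$ is invertible on $Y$, then for $k\geq1$
$$
\ach_{2k}(\ov E)=\Big(\frac{\zeta'}{\zeta}(2k)-\gamma-\log2\pi+\frac{H_{2k-1}}2\Big)\,a(\ch_{2k-1}(E))\,.
$$
If $Y$ is projective over $\Z$, this holds modulo numerical equivalence.
\end{prop}
\begin{pf}
Let $n\in\{2,3\}$ be invertible, so that $a(\log n)=0$. After a finite \'etale base change, $Y$ contains $\zeta_n$. Let $g=\zeta_n$ act on $X\otimes\Z[\zeta_n]$, with Hodge bundle $E'$. There are $n^{2d}$ fixed points in each fibre. For each non-trivial eigenvalue, the eigenbundle of $\ov E'$ is $\ov E$, up to scaling the metric by a power of $n$. The equivariant torsion form vanishes, and the fixed point formula reads \cite[\S\S2, 3]{K}
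$$
n^{2d}\,\widehat{\rm Td}_g(\ov E')\,\widehat{\rm Td}_g(\ov E'^*)=1+a(R_g(E'^*))\,.
$$
The left side is the multiplicative class of $\ov E$ given by $n^2\sinh^2(z/2)/\sinh^2(nz/2)$. Its logarithm is $2\sum_k(n^{2k}-1)\zeta(1-2k)\,\ach_{2k}(\ov E)$. The Lerch zeta functions of the non-trivial $n$-th roots of unity add up to $(n^{1-s}-1)\zeta(s)$. So the logarithm of the right side is
$$
-\sum_k(n^{2k}-1)\big(2\zeta'(1-2k)+H_{2k-1}\zeta(1-2k)\big)\,a(\ch_{2k-1}(E))\,.
$$
Now use the functional equation
$$
-\frac{\zeta'}\zeta(1-2k)=\frac{\zeta'}\zeta(2k)-\gamma-\log2\pi+H_{2k-1}\,.
$$

If $Y$ is projective, the difference of the two sides is thus represented by a cycle above $2$, and also by a cycle above $3$. Its intersection numbers lie in $\Q\log2\cap\Q\log3=0$.
\end{pf}

For a finite set $\Sigma$ of primes, let $\ov E_\Sigma$ be the bundle $E\cap\bigcap_{p\in\Sigma}E_p$, with the squared norm multiplied by
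$$
t_\Sigma:=\Big(2\pi e^\gamma\prod_{p\in\Sigma}p^{1/(p-1)}\Big)^{-1}.
$$
Let $\zeta_\Sigma$ be the zeta function without the Euler factors in $\Sigma$. For an integer $x$ we write $\ov E_x$ for the bundle $\ov E_\Sigma$ with $\Sigma=\{p\le x\}$. In this case $\log t_\Sigma=O(\log x)$ and $\zeta_\Sigma'/\zeta_\Sigma(2k)=O(1/x)$.

\begin{theor}\label{pont}
If $2$ or $3$ is invertible on $Y$, then in $\aCH(\fY)$
$$
\ach_{2k}(\ov E_\Sigma)=\Big(\frac{H_{2k-1}}2+\frac{\zeta_\Sigma'}{\zeta_\Sigma}(2k)\Big)\,a(\ch_{2k-1}(E))\qquad(k\ge1)\,.
$$
If $Y$ is projective over $\Z$, this holds modulo numerical equivalence.
\end{theor}
\begin{pf}
Since $E/E_\Sigma=\bigoplus E/E_p$, the corrections of Theorem \ref{local} add up. Combine them with Proposition \ref{koehler}, the change of metric and $\zeta'/\zeta(2k)=-\sum_p\log p/(p^{2k}-1)$.
\end{pf}

Let $V_\Z=\Z^{2d}$ carry the standard symplectic form $\psi$ and a compatible Euclidean metric. Let $V_\Z\otimes\cO\to\check E$ be the universal Lagrangian quotient on $B_d$, with the quotient metric. By Tamvakis \cite[Th.~1]{Tam}, the Arakelov Chow ring ${\rm CH}(\ov B_d)$ is generated by the classes $\widehat c_i(\check E)$ and the ideal $a(H^*(B_d(\C),\R))$ of invariant forms, which has square zero. The defining relations are
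\begin{equation}\label{tam}
\ach_{2k}(\check E)=\frac{H_{2k-1}}2\,a(\ch_{2k-1}(\check E))\,.
\end{equation}

The forms $\ch_{2k}(\ov E)$ vanish for $k\geq1$, so each $\eta\in H^*(B_d(\C),\R)$ defines a form $\eta(\ov E)$. Consider the ring of sequences
$$
\big(P(\widehat c(\ov E_x))+a(\eta_x(\ov E))\big)_x
$$
in $\aCH(\fY)$, where $P$ is a rational polynomial and $\eta_x$ is a convergent sequence. The sequences with $P=0$ and $\eta_x\to0$ form an ideal. We call the quotient the {\bf limit tautological ring} $\widehat R(Y)$.

\begin{theor}\label{hom}
Let $2$ or $3$ be invertible on $Y$. If $P(\widehat c(\check E))=a(\eta)$ in ${\rm CH}(\ov B_d)$, then for all $\Sigma$
$$
P(\widehat c(\ov E_\Sigma))=a(\eta(\ov E))+\sum_{k=1}^d\frac{\zeta_\Sigma'}{\zeta_\Sigma}(2k)\,a(\eta_k(\ov E))\,,
$$
with classes $\eta_k$ depending only on $P$. In particular there is a ring homomorphism
$$
h:{\rm CH}(\ov B_d)\to\widehat R(Y),\qquad h(\widehat c(\check E))=(\widehat c(\ov E_x))_x,\qquad h(a(\eta))=a(\eta(\ov E))\,.
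$$
\end{theor}
\begin{pf}
The polynomial $P$ vanishes in the cohomology of $B_d$, so $P=\sum_{k\le d}P_k\,\ch_{2k}$. Put $\eta_k=P_k\,\ch_{2k-1}$. Then (\ref{tam}) gives $\eta=\frac12\sum H_{2k-1}\eta_k$, and Theorem \ref{pont} gives the formula.
\end{pf}

{\bf Example:} For $d=1$ one has $\widehat c_1^{\,2}=a(c_1)$ in $\widehat R(Y)$. For $d=2$ one has $\widehat c_1^{\,2}-2\widehat c_2=a(c_1)$ and $\widehat c_2^{\,2}=\frac{11}6a(c_1c_2)$, and hence $\widehat c_1^{\,4}=\frac{17}3a(c_1^3)$.

\section{Estimates for quotients of the Hodge bundle}

On a general Shimura variety the relations of Theorem \ref{pont} do not suffice. For instance, they only see sums over all real places of the underlying field. The missing relations will come from positivity.

Let $Y$ be projective over $\Z$, of relative dimension $N$. Intersection numbers on $\fY$ are computed on an alteration and divided by its degree. We write line bundles additively, and a real number $c$ also denotes the trivial bundle with $\|1\|=e^{-c}$. A Hermitian line bundle is {\bf nef} if its curvature, its degrees on vertical curves and the heights of all algebraic points are non-negative. We use two known results.

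\begin{itemize}
\item Intersection numbers of nef bundles are non-negative. If $\ov P$ is nef and $P$ is big on $Y_\Q$, then $\ov P^{N+1}\le(N+1)\,e(\ov P)\,P^N$, where $e(\ov P)$ is the essential minimum of the height (Zhang's inequality \cite{Zh}).
\item For such $\ov P$, the form $\ov P^{N-1}\cdot\ov U\cdot\ov U'$ is negative semi-definite on the bundles with $P^{N-1}U=0$ (the Hodge index theorem \cite{YZ}).
\end{itemize}

Call a line bundle on $Y_\Q$ {\bf basic} if it is given as a sum of determinants of quotient bundles of $E_\Q$. Quotient lattices and quotient metrics of $\ov E_x$ turn a basic bundle $L$ into a Hermitian line bundle $\ov L_x$ on $\fY$. In the same way $\ov E$ gives $\ov L_0$. After an alteration, $\ov L_0$ is defined on $Y$. The letter $C$ denotes constants independent of $x$.

By Theorem \ref{local}(i), the heights for $\ov L_x$ and $\ov L_0$ differ by at most $C\log x$. The same result shows that $L_x$ is globally generated, hence nef, on the fibres above $p\le x$. The curvature of $\ov L_x$ is semi-positive, since $\ov E$ is Griffiths semi-positive. The next lemma deals with the remaining primes and with heights. It uses jets of theta functions, in the spirit of \cite{Bo}.

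\begin{lemma}\label{nef}
For basic $L$ there are an ample Hermitian line bundle $\ov A$ and a constant $C$ such that $\ov L_x+\frac1x\ov A+C\log x$ is nef for all large $x$.
\end{lemma}
\begin{pf}
Let $\cL$ be a symmetric rigidified line bundle on $X$ inducing four times the polarization, with its cubical metric. It is very ample on the fibres. Choose an ample $\ov A_1$ such that $\pi_*\cL\otimes A_1$ is generated by finitely many sections $s$. Let $m$ be the largest odd integer with $n:=m^2\le x$.

Pass to an alteration on which all $m$-torsion points $y$ are sections and the torsion bundles $y^*\ov\cL$ are trivial. Then $[m]^*t_y^*\ov\cL\cong\ov\cL^n$, where $t_y$ is the translation. So the $[m]^*t_y^*s$ are integral sections of $\cL^n\otimes A_1$ of sup norm at most $C$. They span $H^0(\cL^n)$ on each fibre of characteristic prime to $m$. Indeed, there $[m]_*[m]^*\cL=\bigoplus_yt_y^*\cL$, because $m$ is odd.

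Let ${\bf P}(E)$ be the bundle of quotient lines. A local generator $v$ of $\cO(-1)$ is an invariant vector field on $X$. For any $n+1$ of the above sections $s_0,\dots,s_n$, form the Wronskian
$$
\det\big((v^is_j)(0)\big)_{0\le i,j\le n}
$$
in a local trivialization of $\cL$ compatible with the rigidification. It does not depend on the trivialization, and it is an integral section of $\cO(n(n+1)/2)\otimes A_1^{n+1}$. Since $Y(\C)$ is compact, Cauchy's inequality bounds the entries by $i!\,C^{n+1}$ for $\|v\|=1$. So the Wronskian has sup norm at most $\exp(Cn^2\log n)$.

These Wronskians have no common zero in characteristic $0$ or $p>x$. To see this at a geometric point, choose $s,t\in H^0(\cL)$ such that $t(0)\neq0$ and $f=s/t$ satisfies $f(0)=0$ and $vf(0)\ne0$. The Wronskian of the sections $s^jt^{n-j}$ is a non-zero multiple of $\prod_{j\le n}j!$, and the claim follows by multilinearity.

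Hence $\cO(1)+\frac2n\ov A_1$ is nef on the fibres above $p>x$, and its heights are at least $-C\log x$. Let $W$ be a quotient of $E$ of rank $r$. Restricting to ${\bf P}(W)$, we get the same two properties for $\det\ov W+\frac{2r}n\ov A_1$. For the first, a nef bundle has nef determinant. For the second, let $w$ be an algebraic point of $Y$. The height of the projective space ${\bf P}(W_w)$ is $\adeg\,\ov W_w$ plus a constant, and it is at least $r$ times the infimum of the heights of its points. Together with the remarks before the lemma, this proves the claim.
\end{pf}

\begin{prop}\label{est}
Let $L$ be basic of numerical dimension $\nu<N$.

{\rm(i)} For basic bundles $L_i$ one has
$$
\ov L_x^{\,\nu+2}\cdot\ov L_{1,x}\cdots\ov L_{N-\nu-1,x}=O(x^{-1}\log x)\,.
$$

{\rm(ii)} There are real numbers $b_x$ with the following property. For every morphism $Y'\to Y$ from a projective arithmetic variety of relative dimension $\nu+r$, and all basic bundles $L_i$ on $Y'$,
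$$
\ov L_x^{\,\nu+1}\cdot\ov L_{1,x}\cdots\ov L_{r,x}=b_x\,L^\nu L_1\cdots L_r+O(x^{-1/2}\log x)\,.
$$
\end{prop}
\begin{pf}
Put $\epsilon=1/x$. By Lemma \ref{nef} we may assume that $\ov P=\ov L_x+\epsilon\ov A+C\log x$ and the analogous bundles $\ov P_i$ are nef. Put $\ov B=\ov A+\sum\ov P_i$. The bundle $\ov P+\epsilon\ov B$ has degree $O(\epsilon^{N-\nu})$ and essential minimum $O(\log x)$. Zhang's inequality gives
$$
(\ov P+\epsilon\ov B)^{N+1}=O(\epsilon^{N-\nu}\log x)\,.
$$
All terms in the expansion of the left side are non-negative. So for $0\le j\le N+1$ and every product $\Pi$ of $N+1-j$ factors among $\ov A$ and the $\ov P_i$,
\begin{equation}\label{bound}
\ov P^j\cdot\Pi=O(\epsilon^{j-\nu-1}\log x)\,.
\end{equation}
The same argument without the factor $\epsilon$ shows that any intersection number of $\ov P$, the $\ov P_i$ and fixed Hermitian line bundles is $O(\log x)$.

For (i), substitute $\ov L_x=\ov P-\epsilon\ov A-C\log x$, and likewise for $\ov L_{i,x}$. The terms without a constant factor are $O(\epsilon\log x)$ by (\ref{bound}). Each other non-zero term is $C\log x$ times a geometric intersection number with at least $\nu+1$ factors equal to $P$ or $\epsilon A$. Such a number is $O(\epsilon)$.

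For (ii), choose rational sections of the $L_i$ whose divisors meet properly, in a cycle $Z$ of dimension $\nu$ on $Y'_\Q$. By the induction formula for heights \cite{CT}, the left side is the height $\ov L_x^{\,\nu+1}\cdot Z$ plus local integrals. For large $x$ these vanish at $p>x$, where the models do not depend on $x$. At every other place all the metrics are semi-positive, and the measures contain the factor $c_1(\ov L_x)^{\nu+1}$. They are positive of total mass zero, so they vanish too.

Fix a subvariety $Z_0$ of $Y_\Q$ with $L^\nu Z_0>0$, and put $b_x=(\ov L_x^{\,\nu+1}\cdot Z_0)/(L^\nu Z_0)$. It remains to prove that
$$
\ov L_x^{\,\nu+1}\cdot Z=O(\epsilon^{1/2}\log x)
$$
for each rational $\nu$-cycle $Z$ on $Y_\Q$ with $L^\nu Z=0$.

Choose an irreducible subvariety of dimension $\nu+1$ containing $Z_0$ and the support of $Z$, and replace $Y$ by a regular alteration of its closure. Then $N=\nu+1$ and $L^\nu A>0$, and $Z$ is replaced by a divisor $D$. Give $\cO(D)$ a fixed model and metric. By the argument just given, the height of $D$ is $\ov L_x^{\,\nu+1}\cdot\ov D$ for large $x$.

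Choose $\alpha,\alpha'$ such that $\ov U=\ov P-\alpha\ov A$ and $\ov U'=\ov D-\alpha'\ov A$ satisfy $P^\nu U=P^\nu U'=0$. Both numbers are $O(\epsilon)$. The estimates above give
$$
\ov P^\nu\cdot\ov U^2=O(\epsilon\log x),\qquad\ov P^\nu\cdot\ov U'^2=O(\log x)\,.
$$
By the Hodge index theorem and the Cauchy--Schwarz inequality, $\ov P^\nu\cdot\ov U\cdot\ov U'=O(\epsilon^{1/2}\log x)$. Because $L^\nu D=0$, this number differs from $\ov L_x^{\,\nu+1}\cdot\ov D$ by $O(\epsilon\log x)$.
\end{pf}

\section{Proportionality for compact Shimura varieties}

Let $V=V_\Z\otimes\Q$. Let $(G,{\cal D})$ be a Shimura subdatum of the Siegel datum of $(V,\psi)$ such that $G^{\rm ad}$ is $\Q$-simple and anisotropic. We make the following assumption.

\begin{itemize}
\item[$(*)$] At most one simple factor of ${\rm Lie}\,G^{\rm der}_\C$ acts on each irreducible constituent of $V_\C$. The non-trivial representations of each factor which occur are: the standard representation and its dual in type $A$; the spin representation in type $B$; both half-spin representations in type $D^\R$; the standard representation in types $C$ and $D^{\bf H}$.
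\end{itemize}

Deligne's construction \cite[2.3.10]{D1}, carried out with these representations, gives such a $G$ for every simple anisotropic adjoint datum of abelian type. Thus, up to finite coverings, every compact connected Shimura variety of abelian type is a product of the varieties considered here.

Let $S$ be the neutral component of the Shimura variety, at any neat level preserving $V_\Z\otimes\widehat\Z$. Fix a special point $o\in{\cal D}$ above $S$. It determines a metric on $V_\R$, which we use for $\check E$, and a Lagrangian quotient $E_o=V_\C/V^{-1,0}$. The $G$-orbit of this quotient is the compact dual $\check S\subset B_d$, with the complex structure opposite to that of the Borel embedding. We work over a large number field $K$. By \cite{MP}, the abelian scheme on $S$ extends to a projective model of an alteration of $S$. So the previous sections apply.

Put $G_1=G\cap{\rm Sp}(V)$, and let $M\subset G_1$ be the centralizer of the Hodge cocharacter of $o$. This is a subgroup of ${\rm GL}(E_o)$ containing the scalars. Both $E|_S$ and $\check E|_{\check S}$ have structure group $M$. Any representation $W$ of $M$ embeds in a sum of tensor spaces $E_o^{\otimes i}\otimes E_o^{*\otimes j}$; we choose such an embedding. The induced lattices and metrics give a Hermitian automorphic bundle $\ov W_x$, made from $\ov E_x$, and a Hermitian bundle $\check W$, made from $\check E$.

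By Hirzebruch's theorem \cite{H}, the Chern numbers of these bundles on $S$ are $\kappa$ times those on $\check S$, for a constant $\kappa>0$.

\begin{theor}\label{main}
Let $W_1,\dots,W_r$ be representations of $M$ on which the connected centre of $G_1$ acts trivially. Let $P$ be a polynomial of degree $\dim S+1$ in their arithmetic Chern classes. Then
$$
\adeg_S\,P(\ov W_{1,x},\dots,\ov W_{r,x})=\kappa\cdot\adeg_{\check S}\,P(\check W_1,\dots,\check W_r)+O(x^{-1/2}\log x)\,.
$$
\end{theor}

This applies, for example, to all arithmetic Chern numbers of the cotangent bundle of $S$.

For the proof, choose a maximal $\Q$-torus of $G$ through which $o$ factors, and let $T$ be its intersection with $G_1$. Choose a Borel subgroup $B\supset T$ of $G_1$ fixing the quotient $E_o$. Let $F\to S$ and $\check F=G_1/B\to\check S$ be the associated flag bundles, of dimension $N$. A $(B\cap M)$-subquotient of a sum of tensor spaces again gives Hermitian bundles on both sides. Write
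$$
\ft^*:=X^*(T)\otimes\Q=\fz^*\oplus\bigoplus_\tau\ft_\tau^*\,,
$$
where $\fz^*$ is spanned by the characters of $G_1$ and $\tau$ runs over the simple factors of $G^{\rm ad}_\C$. We order the roots so that $B$-quotient lines of representations of $G_1$ have dominant weights. Let $N_\tau$ be the number of positive roots of the factor $\tau$. Let $I\subset\Sym\,\ft^*$ be the ideal generated by the Weyl invariants of positive degree. It maps to zero in the cohomology of $F$ and of $\check F$.

The next lemma uses neither $(*)$ nor the simplicity of $G^{\rm ad}$.

\begin{lemma}\label{defect}
Let $P$ be a polynomial of degree $N+1$ in the arithmetic Chern classes of finitely many subquotients. Let $f\in\Sym^{N+1}\ft^*$ be obtained by substituting weights for Chern roots. Then
$$
\delta_x(f):=\adeg_F\,P-\kappa\cdot\adeg_{\check F}\,P
$$
depends only on $f$, in the sense that two choices agree for all large $x$. For $\chi\in\fz^*$ there are numbers $c_x(\chi)$ with
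\begin{equation}\label{central}
\delta_x(\chi f)=c_x(\chi)\int_Ff\qquad(f\in\Sym^N\ft^*)\,.
\end{equation}
They do not change on restriction to a Shimura subvariety through $o$.
\end{lemma}
\begin{pf}
{\it Infinite places.} Fix $\sigma:K\to\C$ and $s\in S^\sigma(\C)$. Hodge classes on abelian varieties are absolute \cite{D2}. Hence there is an isomorphism $V_\C\cong H_1(X_s,\C)$ which respects $\psi$ and carries the rational $G_1$-invariant tensors to the corresponding rational Hodge classes.

We may assume that the two Hodge metrics on $V_\C$ are invariant under the same compact form of $G_1$. They then differ by a positive operator $g$ commuting with $G_1$. On rational invariant tensors both metrics are given by $\psi$. So $g$ and $g^{1/2}$ fix all invariant tensors, and $g^{1/2}\in G_1(\C)$. Thus the isomorphism can be chosen isometric. As $M$ contains the scalars, the metrics of $\ov E_x$ and $\check E$ come from reductions to the same maximal compact subgroup of $M(\C)$.

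This has two consequences. First, the metrics of two lines of the same weight differ by the same constant on $F$ and on $\check F$. Second, filter a subquotient by lines. The transgression formula expresses the Bott--Chern forms of the filtration as universal polynomials in the curvature of the principal $M$-bundle and in invariant forms on the fibres; compare \cite{Mo}. After multiplication by Chern forms and integration over the fibres, they become the same Chern--Weil polynomial on $S$ and on $\check S$. By the classical principle they do not contribute to $\delta_x$.

{\it Finite places.} Let $v$ be a place of $K$ above $p\le x$. A $(B\cap M)$-stable flag of $E_o$ embeds $F$ and $\check F$ in the flag bundles of $E$ and $\check E$. Lifting the generic point of $S$ to the tower of congruence coverings identifies $T_p$ with $V_\Z\otimes\Z_p$. By Theorem \ref{local}(i), for each $m$ we get a morphism from $\cF\otimes\Z/p^m$ to the flag bundle of $\check E$, where $\cF$ is a sufficiently large alteration of a model of $F$.

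Caraiani and Scholze \cite[\S2]{CS} proved that the Hodge--Tate quotient of each $p$-adic point of the tower lies in $\check S$, and that the resulting isomorphism $\check E\cong E$ respects the $M$-structures. As $\cF$ is normal, congruences can be tested on points. So our morphisms factor through the closure of $\check F$.

They lift to any normal projective model $\check\cF$ above this closure. Indeed, near $v$ such a model is the blow-up of an ideal containing a power of $p$. For large $m$ its inverse image is a well-defined ideal on $\cF$, which becomes invertible on a further alteration. We write $\rho$ for the lifted morphisms. Then $W_x=\rho^*\check W$ on the fibre at $v$, and vertical Cartier divisors $D$ on $\check\cF$ have pull-backs $\rho^*D$. If two lines of the same weight satisfy $\check W'=\check W(D)$, then $W'_x=W_x(\rho^*D)$.

We claim that, for line bundles $L_i$ given by subquotients,
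\begin{equation}\label{vert}
\rho^*D\cdot L_{1,x}\cdots L_{N,x}=\kappa\;D\cdot\check L_1\cdots\check L_N\,.
\end{equation}
Let $\sum m_ZZ$ be the fibre of $\check\cF$ at $v$. Push the fibre cycle of $\cF$ forward under $\rho$, divide by the degree of the alteration, and write the result as $\sum r_Zm_ZZ$. The number $r_Z$ is unchanged by further alterations and by passing to strict transforms. Near the generic point of $Z$, the divisor $D$ is a rational multiple of the fibre. So by the projection formula the left side of (\ref{vert}) is
$$
\sum_Zr_Z\,{\rm ord}_Z(D)\;Z\cdot\check L_1\cdots\check L_N\,,
$$
and it suffices to prove that $r_Z=\kappa$.

Choose an ample bundle $A$ on $\check\cF$ which is a combination of tautological bundles and vertical divisors. By Lipman's resolution of surfaces, there is a higher model which is regular above all points of codimension $\le2$ of $\check\cF$. Call a component of its fibre {\it relevant} if its image in $\check\cF$ has dimension $\ge N-1$. Let $r$ be the largest value of $r_Z$ on relevant components, and let $D_0$ be the sum of those where it is attained. After a blow-up above points of codimension $\ge3$, we may take $D_0$ to be an effective Cartier divisor, adding only irrelevant components.

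Both $D_0$ and $\rho^*D_0$ are trivial on the generic fibres, so their products with $A^{N-1}$ have degree zero on the full fibres at $v$. Therefore
$$
\sum_Z(r-r_Z)\,m_Z\;Z\cdot D_0\cdot A^{N-1}=0\,.
$$
Irrelevant components contribute zero, and the other terms are non-negative. So no relevant component with $r_Z<r$ meets $D_0$ above a point of codimension two. But the fibre of $\check\cF$ is connected in codimension one, and the resolution has connected fibres. Hence $r_Z=r$ for all relevant $Z$. Intersecting with $A^N$ gives $r=\kappa$, which proves (\ref{vert}).

For large $x$, two given lines of the same weight have equal lattices at all $p>x$. Together with the above, this proves the first assertion.

{\it Central weights.} We may assume that $\chi$ is a character of $G_1$. The associated bundle $\check L$ is trivial on $\check S$, with constant metric. So $\check L(-D)$ comes from ${\rm Spec}\,\cO_K$ for some vertical divisor $D$. The bundle $L$ on $S$ is flat with finite monodromy. Thus for large $x$ the bundle $\ov L_x(-\rho^*D)$ is torsion on the generic fibre, has curvature zero, and is numerically trivial on all fibres. By Zariski's lemma, a multiple of it comes from a ring of integers. Let $c_x(\chi)$ be the difference of the two normalized degrees. This construction commutes with restriction, and (\ref{central}) follows from (\ref{vert}).
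\end{pf}

\noindent{\bf Proof of Theorem \ref{main}:}
Call a homogeneous polynomial $f\in\Sym\,\ft^*$ {\it negligible} if $\delta_x(fu)=O(x^{-1/2}\log x)$ for all $u$ of complementary degree. Multiplication by the product of the positive roots of $M$ turns Chern numbers on $S$ and $\check S$ into numbers on $F$ and $\check F$, up to a common non-zero factor. So we have to show that every element of $\Sym^{N+1}(\bigoplus\ft_\tau^*)$ is negligible.

{\it Step 1: four kinds of negligible polynomials.}

(a) The elements of $\fz^*I$ are negligible, by (\ref{central}).

(b) A polynomial of degree $N+1$ fixed by a simple reflection of $M$ is negligible. Indeed, it is a polynomial in the Chern classes of Hermitian bundles pulled back from a partial flag bundle of dimension $N-1$. Both of its arithmetic degrees vanish.

(c) The sum of the $2k$-th powers of the weights of $V$ is negligible for $k\geq1$. This is Theorem \ref{pont}, combined with (\ref{tam}).

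(d) Let $\lambda$ be a sum of determinants of $(B\cap M)$-quotients of $E_o$. Let $\nu(\lambda)$ be the number of positive roots not orthogonal to $\lambda$. On $\check F$, the corresponding Hermitian bundle is pulled back from a subvariety of dimension $\nu(\lambda)$ of a product of Grassmannians of $V_\Z$. On $F$ it is basic, of numerical dimension $\nu(\lambda)$. So $\lambda^{\nu(\lambda)+2}$ is negligible by Proposition \ref{est}(i). By (a), this remains true for all $\lambda$ in the cone $\cal C$ generated by the projections of such weights to $\bigoplus\ft^*_\tau$.

{\it Step 2: reduction to one factor.}
The weights of $V$ are those of $E_o$ and their negatives. By $(*)$, the cone ${\cal C}\cap\ft_\tau^*$ therefore spans $\ft^*_\tau$ for each $\tau$. Apply (d) to the weights with $\tau$-component zero, for which $\nu\le N-N_\tau$. By polarization, every monomial in $\Sym^{N+1}(\bigoplus\ft^*_{\tau'})$ of degree $<N_\tau$ in the factor $\tau$ is negligible.

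The remaining monomials have degree $N_\tau+1$ in one factor $\tau$ and degree $N_{\tau'}$ in each other factor $\tau'$. Fix $\tau$ and a monomial $w$ of these degrees in the other factors. Let $\delta$ be any linear form on $\Sym^{N+1}\ft^*$ which kills the negligible elements, and put
$$
\delta_\tau(f)=\delta(fw)\qquad(f\in\Sym^{N_\tau+1}\ft^*_\tau)\,.
$$
It suffices to show that $\delta_\tau=0$.

By (b), $\delta_\tau$ is anti-invariant under the Weyl group of $M$. Let $p_{2k,\tau}$ be the sum of the $2k$-th powers of the weights of the factor $\tau$ on $V$. By $(*)$, the polynomial in (c) equals $\sum_{\tau'}p_{2k,\tau'}$ modulo $\fz^*I$. Multiply it by $uw$ with $u\in\Sym^{N_\tau+1-2k}\ft_\tau^*$. The terms with $\tau'\ne\tau$ have degree $<N_\tau$ in the factor $\tau$. Hence
\begin{equation}\label{sum}
\delta_\tau(p_{2k,\tau}\,u)=0\qquad\mbox{for all }k\geq1\mbox{ and all }u\,.
\end{equation}

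{\it Step 3: compact factors and the types $B$, $C$.}
Put $q(\lambda)=\delta_\tau(\lambda^{N_\tau+1})$, and let $\Delta$ be the product of the positive coroots of $\tau$. If $\tau$ is compact, then $q$ is anti-invariant under the full Weyl group. So $q/\Delta$ is an invariant linear form, and it vanishes. From now on let $\tau$ be non-compact. We use the standard coordinates $e_1,\dots,e_n$ on the weights.

In type $C$ the $p_{2k,\tau}$ generate all Weyl invariants. The same holds in type $B$. There the spin character is $\prod2\cosh(e_i/2)$, and all even Taylor coefficients of positive degree of $\log\cosh$ are non-zero. Every polynomial of degree $N_\tau+1$ lies in the ideal of invariants, so (\ref{sum}) gives $\delta_\tau=0$.

{\it Step 4: the types $A$ and $D^\R$.}
Here all fundamental weights lie in $\cal C$. In type $A$, the standard representation contributes the weights $e_1,\dots,e_a$ to $E_o$, and its dual contributes $-e_n,\dots,-e_{a+1}$. Partial sums of these give all fundamental weights. In type $D^\R$, the half-spin representations contribute the weights $\frac12(e_1\pm e_2\pm\dots\pm e_n)$. The two highest ones are fundamental. For $j\le n-2$, those whose first $j$ signs are positive add up to a multiple of $e_1+\dots+e_j$.

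By (d), $q$ therefore vanishes on the wall of the non-compact simple root. Since the root system is simply laced, the Weyl group of $M$ permutes the positive non-compact roots transitively. By anti-invariance, $q$ then vanishes on all walls, compact or not. So $q=\Delta\ell$ with $\ell$ linear. By (\ref{sum}) for $k=1$, the polynomial $q$ is harmonic. As $\Delta$ is harmonic too, the derivative of $\Delta$ along the gradient of $\ell$ vanishes. The coroots span, so $\ell=0$.

This proves the theorem in all types but $D^{\bf H}$.

{\it Step 5: the type $D_n^{\bf H}$, $n\ge4$.}
A standard constituent for $\tau$ contributes a summand $U$ of $E_o$. Its weights are $e_1+\chi,\dots,e_n+\chi$ with $\chi\in\fz^*$. We first show that $e_1^{2n-1}$ is negligible, by comparing $S$ with a variety of type $A$.

The torus $T$ is compact over $\R$. Hence there is a totally real field $k$ over which the Galois group acts on $X^*(T)$ by $\pm1$. Put $y_i=e_i$ for $i<n$ and $y_n=-e_n$. The Levi subgroup $G'\subset G_k$ with roots $y_i-y_j$ is defined over $k$. In the Weil restrictions of $G_k$ and of $G'$, take the subgroups with rational similitude factor. They act on $V\otimes k^4$, equipped with $\psi$ times the trace form. By the four squares theorem, this space is isometric to a power of $V$. At suitable levels we obtain Shimura varieties through $o$ with maps
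$$
S\longrightarrow S^\sharp\longleftarrow S'\,.
$$

The group $G^{\rm ad}$ comes from a skew-Hermitian form of rank $n\geq4$ over a quaternion algebra. Such a form is isotropic at all finite places, and isotropy satisfies the Hasse principle \cite[Ch.~10]{Sch}. So $G^{\rm ad}(\R)$ has a compact factor, and $S^\sharp$ and $S'$ are compact. The variety $S'$ is of type $A_{n-1}$ and satisfies $(*)$, so the theorem holds for it.

The bundle $U$ extends to a quotient of the Hodge bundle of $S^\sharp$. On $S$ this changes $\ov U_x$ and $\check U$ only by a common constant Hermitian line. The bundle $\cO(1)$ on ${\bf P}(U)\to S^\sharp$ has numerical dimension $2n-2$. Indeed, on the compact dual it is pulled back, with its lattice and metric, from a quadric of that dimension. On the compact dual the identity of Proposition \ref{est}(ii) therefore holds exactly, with a constant $\check b$.

Apply Proposition \ref{est}(ii) to $F\to{\bf P}(U)$ and to ${\bf P}(U)|_{S'}$. Let $s_j$ be the complete symmetric polynomial of degree $j$ in $n$ variables. Up to $O(x^{-1/2}\log x)$ we get
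\begin{align}
\delta_x\big((e_1+\chi)^{2n-1}u\big)&=(b_x-\check b)\int_Fe_1^{2n-2}u\,,\label{one}\\
\delta_x'\big(s_n(e_1+\chi,\dots,e_n+\chi)\,u'\big)&=(b_x-\check b)\int_{S'}s_{n-1}(e)\,u'\,.\label{two}
\end{align}
Here $\delta'_x$ is the defect on $S'$, and $u'$ is a product of first Chern classes on $S'$. For (\ref{two}) we used that the direct image of $\widehat c_1(\cO(1))^{2n-1}$ is the arithmetic class $s_n$ plus $a$ of a universal Chern polynomial \cite{Mo}. The latter has no defect.

On the factor ${\bf P}^{n-1}$ of $\check S'$ with roots $y_i-y_j$, the bundle $\check U$ is the sum of $\cO(1)$ and the universal quotient bundle. So $u'$ can be chosen to make the integral in (\ref{two}) non-zero. Next,
$$
s_n(e_1+\chi,\dots,e_n+\chi)\equiv s_n(e)+(2n-1)\chi\,s_{n-1}(e)\pmod{\chi^2}\,.
$$
The polynomial $s_n(e)$ lies in the ideal generated by the invariants of $D_n$. Each of these invariants is symmetric in the $y_i$ and has degree $\ge2$. Modulo the ideal in (a) for $S'$, it is thus an invariant polynomial in the roots of $S'$. By (a) and Step 4 for $S'$, the term $s_n(e)u'$ has defect $O(x^{-1/2}\log x)$. Now (\ref{central}) and (\ref{two}) give
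$$
b_x-\check b=(2n-1)c_x(\chi)+O(x^{-1/2}\log x)\,.
$$
Inserting this in (\ref{one}) and using (\ref{central}) again, we find that $e_1^{2n-1}$ is negligible.

Finally let $J$ be the ideal generated by the symmetric polynomials of positive degree in the $e_i^2$. By (\ref{sum}), $\delta_\tau$ kills $J$. With ${\rm Pf}=e_1\cdots e_n$, the ideal of invariants of $D_n$ is $I_\tau=J+({\rm Pf})$, and ${\rm Pf}\cdot I_\tau\subset J$. By Poincar\'e duality in $\Sym\,\ft_\tau^*/I_\tau$, there is a class $\eta$ in this ring with
$$
\delta_\tau({\rm Pf}\cdot u)=\int\eta u\qquad\mbox{for all }u\,.
$$
The class $\eta$ determines $\delta_\tau$, and it is symmetric by anti-invariance.

Modulo $J$ one has $e_1^{2n-1}=\pm{\rm Pf}\cdot e_2\cdots e_n$. Hence $\eta\,e_2\cdots e_n=0$. But $e_2\cdots e_n$ is a polynomial of degree $n-1$ in $e_1$, with symmetric coefficients and leading coefficient $\pm1$. By the projective bundle formula, $1,e_1,\dots,e_1^{n-1}$ are linearly independent over the symmetric classes. So $\eta=0$ and $\delta_\tau=0$.
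\hfill{\bf Q.E.D.}

\begin{thebibliography}{MR2}
\small
\bibitem[ALB]{ALB} J. Ansch\"utz, A.-C. Le Bras, Prismatic Dieudonn\'e theory, Forum Math. Pi 11 (2023).
\bibitem[Bo]{Bo} J.-B. Bost, P\'eriodes et isog\'enies des vari\'et\'es ab\'eliennes sur les corps de nombres, Ast\'erisque 237 (1996).
\bibitem[BH]{BH} J. H. Bruinier, B. Howard, Arithmetic volumes of unitary Shimura varieties, arXiv:2105.11274.
\bibitem[CS]{CS} A. Caraiani, P. Scholze, On the generic part of the cohomology of compact unitary Shimura varieties, Ann. of Math. 186 (2017).
\bibitem[CT]{CT} A. Chambert-Loir, A. Thuillier, Mesures de Mahler et \'equidistribution logarithmique, Ann. Inst. Fourier 59 (2009).
\bibitem[Co]{Co} P. Colmez, P\'eriodes des vari\'et\'es ab\'eliennes \`a multiplication complexe, Ann. of Math. 138 (1993).
\bibitem[D1]{D1} P. Deligne, Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques, Proc. Sympos. Pure Math. 33, part 2 (1979).
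\bibitem[D2]{D2} P. Deligne, Hodge cycles on abelian varieties, Lecture Notes in Math. 900 (1982).
\bibitem[dJ]{dJ} A. J. de Jong, Smoothness, semi-stability and alterations, Publ. Math. IH\'ES 83 (1996).
\bibitem[Fa]{Fa} L. Fargues, La filtration canonique des points de torsion des groupes $p$-divisibles, Ann. Sci. \'ENS 44 (2011).
\bibitem[FYZ]{FYZ} T. Feng, Z. Yun, W. Zhang, Arithmetic volumes of moduli stacks of shtukas, arXiv:2601.18557.
\bibitem[H]{H} F. Hirzebruch, Automorphe Formen und der Satz von Riemann--Roch, Symposium internacional de topolog\'\i a algebraica, Mexico (1958).
\bibitem[H\"o]{Ho} F. H\"ormann, The geometric and arithmetic volume of Shimura varieties of orthogonal type, arXiv:1105.5357.
\bibitem[JP]{JP} B. Jung, A.-M. von Pippich, The arithmetic volume of the moduli space of abelian surfaces, arXiv:2205.11864.
\bibitem[K]{K} K. K\"ohler, A Hirzebruch proportionality principle in Arakelov geometry, arXiv:math/0105102.
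\bibitem[K\"u]{Ku} U. K\"uhn, Generalized arithmetic intersection numbers, J. reine angew. Math. 534 (2001).
\bibitem[MP]{MP} K. Madapusi Pera, Toroidal compactifications of integral models of Shimura varieties of Hodge type, Ann. Sci. \'ENS 52 (2019).
\bibitem[MR1]{MR1} V. Maillot, D. R\"ossler, Conjectures sur les d\'eriv\'ees logarithmiques des fonctions $L$ d'Artin aux entiers n\'egatifs, arXiv:math/0201234.
\bibitem[MR2]{MR2} V. Maillot, D. R\"ossler, Conjectures on the logarithmic derivatives of Artin $L$-functions II, arXiv:1808.03068.
\bibitem[Mo]{Mo} C. Mourougane, Computations of Bott--Chern classes on ${\bf P}(E)$, Duke Math. J. 124 (2004).
\bibitem[PST]{PST} J. Pila, A. Shankar, J. Tsimerman, Canonical heights on Shimura varieties and the Andr\'e--Oort conjecture, arXiv:2109.08788.
\bibitem[PS]{PS} V. Pilloni, B. Stroh, Cohomologie coh\'erente et repr\'esentations galoisiennes, Ann. Math. Qu\'ebec 40 (2016).
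\bibitem[Sch]{Sch} W. Scharlau, Quadratic and Hermitian forms, Springer (1985).
\bibitem[So]{So} C. Soul\'e, D. Abramovich, J.-F. Burnol, J. Kramer, Lectures on Arakelov geometry, Cambridge University Press (1992).
\bibitem[Tam]{Tam} H. Tamvakis, Arakelov theory of the Lagrangian Grassmannian, J. reine angew. Math. 516 (1999).
\bibitem[Tan]{Tang} S. Tang, Concentration theorem and relative fixed point formula of Lefschetz type in Arakelov geometry, J. reine angew. Math. 665 (2012).
\bibitem[Yu]{Yu} X. Yuan, Modular heights of quaternionic Shimura curves, arXiv:2205.13995.
\bibitem[YZ]{YZ} X. Yuan, S.-W. Zhang, The arithmetic Hodge index theorem for adelic line bundles, Math. Ann. 367 (2017).
\bibitem[Zh]{Zh} S.-W. Zhang, Positive line bundles on arithmetic varieties, J. Amer. Math. Soc. 8 (1995).
\end{thebibliography}
\end{document}
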